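\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\def\d{\mathrm{d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}

\title{Critical Behaviour of the Vertex-Reinforced Jump Process on a Galton--Watson Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the vertex-reinforced jump process on a Galton--Watson tree at distance $\eps$ above its recurrence--transience threshold. We show that the total time at the root, divided by $e^{c_*/\sqrt\eps}$ with an explicit $c_*$, has a non-degenerate limit law. We also find a formula for the speed and prove that the speed is equivalent to a constant times $\eps^{-3/2}e^{-c_*/\sqrt\eps}$. On regular trees this establishes, for the $\mathbb H^{2|2}$ model, the critical behaviour predicted by Zirnbauer and Efetov.
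\end{abstract}

\section{Introduction}

The vertex-reinforced jump process (VRJP) is a continuous-time walk attracted by the vertices where it has already spent time. It was first studied by Davis and Volkov \cite{DV02,DV04}. Take a locally finite graph and a weight $W>0$, and define the local time of a vertex $x$ by
\[
Z_x(t):=1+\int_0^t\mathbf 1_{\{X_s=x\}}\,\d s .
\]
Given its past, the VRJP $(X_t)_{t\ge0}$ jumps from its current position to a neighbour $y$ at rate $WZ_y(t)$. Sabot and Tarr\`es \cite{ST} related it to the edge-reinforced random walk and to the supersymmetric hyperbolic sigma model $\mathbb H^{2|2}$, a toy model for the Anderson transition.

Our graph is a Galton--Watson tree $\T$ with offspring law $(p_n)_{n\ge0}$, generating function $f$ and mean $m\in(1,\infty)$. Let $\mathcal S$ be the event that $\T$ is infinite, and $q:=1-\P(\mathcal S)$. We write $\rho$ for the root, $|x|$ for the generation of $x$, $x_*$ for its parent, $xi$ ($1\le i\le\nu(x)$) for its children and $\T_x$ for the subtree rooted at $x$. The process starts at $\rho$, and $\P$ averages over both the tree and the process. Set
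\begin{equation}\label{Lambda}
\L(W,k):=\sqrt{\frac W{2\pi}}\int_{\mathbb R}e^{-W(\cosh t-1)}\cos(kt)\,\d t ,
\end{equation}
\def\L{\Lambda}%
a function that we denote by $\Lambda(W,k)$ from now on, and let $W_c$ be the solution of $m\Lambda(W_c,0)=1$. Basdevant and Singh \cite{BS} proved that the VRJP is transient on $\mathcal S$ exactly when $W>W_c$. In that phase
\[
\sigma:=Z_\rho(\infty)
\]
is finite on $\mathcal S$. We are interested in what happens as $\eps:=W-W_c$ decreases to $0$.

For the $d$-ary tree, Poudevigne-Auboiron and Wildemann \cite{PW} found constants $c,C>0$ such that
\begin{equation}\label{PWbound}
e^{c/\sqrt\eps}\le\E[\sigma-1]\le e^{C/\sqrt\eps}
\end{equation}
for small $\eps$, and the same bounds for the order parameter of the $\mathbb H^{2|2}$ model. The physics literature contains a sharper prediction. For Efetov's sigma model on the Bethe lattice, Zirnbauer \cite{Z} and Efetov (see \cite{Ef}) argued that one scale $\exp(\mathrm{const}/\sqrt\eps)$ governs the ordered phase, and that the diffusion constant vanishes like $\eps^{-3/2}\exp(-\mathrm{const}/\sqrt\eps)$. Gruzberg and Mirlin \cite{GM} argued that this type of analysis carries over to $\mathbb H^{2|2}$. To our knowledge, \eqref{PWbound} is the best rigorous result, and even the convergence of $\sqrt\eps\log\E[\sigma]$ was open. We determine the asymptotics up to a factor $1+o(1)$.

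We introduce the positive constants
\begin{equation}\label{constants}
a:=m\,\partial_W\Lambda(W_c,0),\qquad b:=-\frac m2\,\partial_k^2\Lambda(W_c,0),\qquad c_*:=\pi\sqrt{b/a}.
\end{equation}
Let $B_W$ be a random variable with density
\begin{equation}\label{Bdensity}
\sqrt{\frac W{2\pi y}}\exp\Big(-\frac{W(y-1)^2}{2y}\Big),\qquad y>0 .
\end{equation}
The limit law comes from the equation
\begin{equation}\label{wave}
\tau_*\overset{(d)}=B_{W_c}\,\sigma_*,\qquad \sigma_*:=\min_{1\le i\le\nu}\tau_{*,i}.
\end{equation}
Here $\nu$ has the offspring law, the $\tau_{*,i}$ are copies of $\tau_*$, all these variables and $B_{W_c}$ are independent, and $\min\emptyset=\infty$. A solution with values in $(0,\infty]$ which is not a.s.\ infinite is unique up to a constant factor (Fact \ref{fact_unique}). The function $G_*(z):=m\P(\tau_*\le z)-\P(\sigma_*\le z)$ is nondecreasing. We fix the factor, and define a constant $g_*>0$, by
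\begin{equation}\label{normalisation}
\int_0^\infty z^{-1/2}\log(8z)\,\d G_*(z)=0,\qquad g_*:=\int_0^\infty z^{-1/2}\,\d G_*(z).
\end{equation}
The existence of a solution and the convergence of these integrals are part of the proof.

\begin{theorem}\label{thm_time}
Suppose that $m>1$ and $f''(1)<\infty$. As $\eps\downarrow0$, the variable $e^{-c_*/\sqrt\eps}\sigma$ converges in distribution to $\sigma_*$, and $\P(\sigma_*=\infty)=q$. If moreover $p_0=p_1=0$, then for every $p>0$,
\[
\E[\sigma^p]\sim\E[\sigma_*^p]\,e^{pc_*/\sqrt\eps},\qquad \E[\sigma_*^p]\in(0,\infty).
\]
\end{theorem}

The second result concerns the \textbf{speed} $v(W):=\lim_{t\to\infty}|X_t|/t$. This is where the polynomial correction appears.

\begin{theorem}\label{thm_speed}
Suppose that $m>1$ and $f''(1)<\infty$. As $\eps\downarrow0$,
\[
v(W_c+\eps)\sim\frac{\pi g_*^2}{2m\,a^{3/2}\,b^{1/2}\int_q^1f(y)\,\d y}\;\eps^{-3/2}\,e^{-c_*/\sqrt\eps}.
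\]
\end{theorem}

Theorem \ref{thm_speed} rests on an exact formula. Attach a parent $\rho_*$ to the root, start the VRJP at $\rho_*$, and let $\tau$ be its final local time at $\rho_*$. Put $H(z):=\P(\tau>z)$ and $h:=-H'$.

\begin{theorem}\label{thm_formula}
Suppose that $m\in(1,\infty)$ and $W>W_c$. Almost surely on $\mathcal S$, the speed exists and equals
\begin{equation}\label{formula}
v(W)=\frac{\mathscr C}{\int_q^1f(y)\,\d y},\qquad\text{where}\quad\mathscr C:=\int_1^\infty f'(H(z))\,h(z)^2\,\d z\in(0,\infty).
\end{equation}
\end{theorem}

The speed of the VRJP was studied by Collevecchio \cite{C} on regular trees and by Chen and Zeng \cite{CZ} on Galton--Watson trees; we know of no earlier formula for it. It is shown in \cite{CZ} that the discrete-time sequence of jumps can be transient with zero speed. By \eqref{formula}, this never happens to the process in its own time, even if the tree has leaves.

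Now let $\T$ be the $d$-ary tree, $d\ge2$. Consider the $\mathbb H^{2|2}$ model on its first $n$ generations, with inverse temperature $W$ and magnetic field $\mathsf h$, as defined in \cite[Section 1.2]{PW}. Let $\mathsf x_j$ be a transverse bosonic coordinate of the spin at $j$. We write $\langle\cdot\rangle_W^+$ for the limit of the expectation as $n\to\infty$ and then $\mathsf h\downarrow0$.

\begin{corollary}\label{cor}
On the $d$-ary tree, $\langle\mathsf x_\rho^2\rangle^+_{W_c+\eps}\sim\E[\sigma_*]\,e^{c_*/\sqrt\eps}$ as $\eps\downarrow0$. For every $W>W_c$,
\[
\lim_{|j|\to\infty}d^{|j|}\,\langle\mathsf x_\rho\mathsf x_j\rangle_W^+=\frac1{v(W)} .
\]
\end{corollary}

Thus $v$ is the inverse amplitude of the two-point function and plays the role of the diffusion constant. We do not treat Efetov's model itself.

Our starting point is the method of Qian and Xiao \cite{QX} for walks in Dirichlet environment, which extends A\"id\'ekon's work \cite{A} on biased walks. They show that reversing a reinforced path only produces a factor attached to one edge, depending on the number of times this edge is crossed. The stationary environment is then a double tree: two independent Galton--Watson trees joined by that edge and reweighted. For the VRJP, we sum over the number of crossings at fixed local times and obtain a symmetric edge weight $Q$. The local times at the two ends of a distant edge of the escape ray have stationary density
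\begin{equation}\label{double}
\mathscr C^{-1}\,h_\sigma(z^-)\,Q(z^-,z^+)\,h_\sigma(z^+),
\end{equation}
where $h_\sigma$ is the density of $\sigma$. The mass $\mathscr C$ of this double tree gives the speed. Furthermore, $Q$ is the radial kernel of a random walk on the hyperbolic plane. Its eigenfunctions provide an exact identity which locates the scale of $\sigma$, and Plancherel's formula evaluates $\mathscr C$.

Several other ideas are borrowed. The edge-by-edge construction and the explicit study of the process on two vertices go back to \cite{DV02,DV04,BS}. Reading local times as a Markov chain is the Ray--Knight method, as in \cite{KKS}. For biased walks, the stationary law along the escape ray was found in \cite{Lin,R}, and a symmetry of the linearised recursion is exploited in \cite{S}. Matching an oscillating solution of the linearised equation with a nonlinear front is the heuristic of \cite{Z,Ef}, and also of Brunet and Derrida \cite{BD}. Rigorous counterparts for branching processes with killing can be found in \cite{GHS,BBS}.

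Section \ref{sec_prelim} collects the facts that we use. In Section \ref{sec_ray} we carry out the path reversal, describe the local times along the escape ray and prove Theorem \ref{thm_formula}. Section \ref{sec_critical} contains the proofs of Theorems \ref{thm_time} and \ref{thm_speed} and of Corollary \ref{cor}.

\section{Preliminaries}\label{sec_prelim}

\subsection{Facts about VRJP on Trees}

Consider the VRJP on two vertices $\{0,1\}$, started at $0$. For $s,z\ge1$, let $\Phi(s)$ be the value of $Z_0$ when $Z_1$ first exceeds $s$, and let $\Psi(z)$ be the value of $Z_1$ when $Z_0$ first exceeds $z$. Both functions are nondecreasing.

On a tree, $Z_x$ is frozen while the walk is outside $\T_x$, and $Z_{x_*}$ is frozen while it is inside. The rates of crossing the edge $(x_*,x)$ depend only on these two local times. This leads to the following restriction principle.

\begin{fact}[\cite{DV04,BS}]\label{fact_restriction}
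Attach to each edge $(x_*,x)$ an independent copy of the two-vertex process, with $x_*$ in the role of $0$. Let a walk started at the root cross each edge when the local times at its ends reach the values at which the attached copy jumps. This walk is the VRJP.
\end{fact}

We write $\Phi_x$ for the copy of $\Phi$ attached to $(x_*,x)$. The same copies define a VRJP on every subtree, started at the root of the subtree. Each walk is defined up to a possible explosion time, and $Z_x(\infty)$ is the local time at the end of its trajectory. The proof of Theorem \ref{thm_formula} will show that there is no explosion.

The substitution $y=2\sqrt W\sinh(t/2)$ gives $\Lambda(W,0)=\E[(1+Y^2/(4W))^{-1/2}]$ with $Y$ standard normal. Hence $\Lambda(\cdot,0)$ increases from $0$ to $1$ with a positive derivative. In particular $W_c$ is well defined and $a>0$.

\begin{fact}[\cite{BS}]\label{fact_transient}
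If $W>W_c$, then a.s.\ on $\mathcal S$ the VRJP visits each vertex finitely many times and spends a finite time there.
\end{fact}

In \cite{BS} the parameter is the initial local time, whose square is our $W$.

\subsection{Facts about Legendre Functions}

For $z\ge1$ and $-\frac12\le\operatorname{Re}\alpha\le0$, let
\begin{equation}\label{Laplace}
P_\alpha(z):=\frac1\pi\int_0^\pi\big(z+\sqrt{z^2-1}\cos\theta\big)^\alpha\,\d\theta .
\end{equation}
For real $k$, the function $\varphi_k:=P_{-1/2+ik}$ is real. If $F$ is an integrable function on $[1,\infty)$, we set $\widehat F(k):=\int_1^\infty\varphi_k(z)F(z)\,\d z$. The following is classical; see \cite[Chapter III]{Er} and \cite{He}.

\begin{fact}\label{fact_Legendre}
We have $|P_\alpha|\le1$ and $|\varphi_k|\le\varphi_0$. Moreover,
\begin{gather}
\frac1\pi\int_0^\pi P_\alpha\big(sz+\sqrt{(s^2-1)(z^2-1)}\cos\theta\big)\,\d\theta=P_\alpha(s)P_\alpha(z),\label{product}\\
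\varphi_k(\cosh r)=\frac{\sqrt2}\pi\int_0^r\frac{\cos(kt)}{\sqrt{\cosh r-\cosh t}}\,\d t,\label{Mehler}\\
\int_1^\infty F_1F_2\,\d z=\int_0^\infty\widehat F_1(k)\widehat F_2(k)\,k\tanh(\pi k)\,\d k\qquad(F_1,F_2\in L^1\cap L^2\text{ real}).\label{Plancherel}
\end{gather}
\end{fact}

The bracket in \eqref{Laplace} lies between $z(1-|\cos\theta|)$ and $2z$. Therefore
\begin{equation}\label{Pbounds}
\varphi_0(z)\ge(2z)^{-1/2},\qquad(2z)^{-1/3}\le P_{-1/3}(z)\le Cz^{-1/3}.
\end{equation}
We also need an expansion which is uniform as $k\to0$. Throughout, $\sin(kw)/k$ means $w$ when $k=0$.

\begin{lemma}\label{lem_phi}
Uniformly in $k\ge0$ and $z\ge1$,
\[
\varphi_k(z)=\frac{\sqrt2}{\pi\sqrt z}\Big[\frac{\sin(k\log 8z)}k+O\big(k\wedge1+z^{-1/2}\big)\Big].
\]
\end{lemma}

\begin{proof}
Write $z=\cosh r$. For $r\le1$ all the terms are bounded, so assume $r\ge1$. Let $w(s):=(1-e^{-s})^{-1/2}$. The function $w-1$ is positive, decays exponentially and has integral $\log4$ over $(0,\infty)$. Since $\cosh r-\cosh t=\frac12e^r(1-e^{-r-t})(1-e^{-r+t})$, formula \eqref{Mehler} reads
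\[
\frac\pi2e^{r/2}\varphi_k(z)=\int_0^rw(r+t)\,w(r-t)\cos(kt)\,\d t .
\]
As $w(r+t)=1+O(e^{-r})$, the right-hand side equals
\[
\frac{\sin kr}k+\int_0^r(w(s)-1)\cos(k(r-s))\,\d s+O(re^{-r})=\frac{\sin kr}k+(\log4)\cos kr+O(k\wedge1+re^{-r}).
\]
The two main terms add up to $\sin(k(r+\log4))/k+O(k\wedge1)$. It remains to insert $e^r=2z(1+O(z^{-2}))$.
\end{proof}

\subsection{Facts about the Smoothing Transform}

From \eqref{Bdensity},
\begin{equation}\label{lambda}
\lambda_W(\alpha):=\E[B_W^\alpha]=\sqrt{\frac W{2\pi}}\int_{\mathbb R}\cosh\big((\alpha+\tfrac12)t\big)\,e^{-W(\cosh t-1)}\,\d t .
\end{equation}
In particular $\lambda_W(-\frac12+ik)=\Lambda(W,k)$, and $\lambda_W(\alpha)>\Lambda(W,0)$ for real $\alpha\ne-\frac12$. We use a special case of \cite[Theorems 2.1 and 2.2]{ABM}.

\begin{fact}\label{fact_unique}
Let $T_1,T_2,\dots$ be i.i.d.\ positive variables with a density, independent of $\nu$. Suppose that for some $\theta_0>0$ we have $1=m\E[T_1^{\theta_0}]<m\E[T_1^\theta]<\infty$ for all $\theta\in[0,\theta_0)$. Consider the continuous nonincreasing functions $M:[0,\infty)\to[0,1]$ with $M(0)=1$ and $M\not\equiv1$ which solve $M(z)=\E[\prod_{i\le\nu}M(zT_i)]$. Any two of them differ by a linear rescaling of $z$.
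\end{fact}

By \eqref{lambda}, the hypotheses hold for $T_i\overset{(d)}=1/B_{W_c}$ and $\theta_0=\frac12$. Taking $M(z)=\P(\sigma_*>z)$ gives the uniqueness claimed after \eqref{wave}.

\section{Asymptotic distribution of the local times along the ray}\label{sec_ray}

In this section we assume only $m\in(1,\infty)$ and $W>W_c$.

\subsection{Path Reversal}

\begin{lemma}\label{lem_reversal}
For $s\ge1$, the variable $\Phi(s)$ has density $Q(s,\cdot)$ on $[1,\infty)$, where
\begin{equation}\label{Q}
Q(s,z):=We^{-W(sz-1)}\sum_{n\ge0}\frac1{n!^2}\Big(\frac{W^2(s^2-1)(z^2-1)}4\Big)^n .
\end{equation}
The $n$-th term corresponds to the paths with $n$ jumps from $1$ to $0$. The kernel $Q$ is symmetric, and $0<Q\le W$. Let $U-1$ be exponential of rate $W$, and let $\Theta$ be independent and uniform on $[0,\pi]$. Then
\begin{equation}\label{cosine}
\Phi(s)\overset{(d)}=sU+\sqrt{(s^2-1)(U^2-1)}\cos\Theta,\qquad U+\sqrt{U^2-1}\cos\Theta\overset{(d)}=B_W .
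\end{equation}
Finally, $\E[P_\alpha(\Phi(s))]=\lambda_W(\alpha)P_\alpha(s)$ for $-\frac12\le\operatorname{Re}\alpha\le0$.
\end{lemma}

\begin{proof}
Consider a path stopped when $Z_1$ first exceeds $s$. Suppose that it leaves $0$ at local times $z_1<\dots<z_n<z$ and leaves $1$ at local times $s_1<\dots<s_n<s$. The total jump rate integrates to $W\int(Z_1\,\d Z_0+Z_0\,\d Z_1)=W(sz-1)$. The rates of the successive jumps are $W,Wz_1,Ws_1,\dots,Wz_n,Ws_n$. Hence the path has density
\[
W^{2n+1}e^{-W(sz-1)}\,\d z\prod_{i=1}^nz_i\,\d z_i\;s_i\,\d s_i .
\]
In the variables $z_i^2/2$ and $s_i^2/2$, this depends only on $n$ and, symmetrically, on $(s,z)$. So a path and its reversal have the same weight. Integrating over the $z_i$ and $s_i$ gives \eqref{Q}.

The series in \eqref{Q} is the Bessel function $I_0(W\sqrt{(s^2-1)(z^2-1)})$, so
\[
Q(s,z)=\frac W{2\pi}\int_0^{2\pi}\exp\Big(-W\big[sz-\sqrt{(s^2-1)(z^2-1)}\cos\theta-1\big]\Big)\,\d\theta\le W.
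\]
In polar coordinates $(r,\theta)$ on the hyperbolic plane, the area element is $\d(\cosh r)\,\d\theta$. Take a point $A$ with $\cosh r=s$, and sample a point $A'$ with density $\frac W{2\pi}e^{-W(\cosh\mathrm{dist}(A,A')-1)}$. By the law of cosines, $Q(s,\cdot)$ is the density of $\cosh r$ at $A'$. Using instead polar coordinates centred at $A$, we get the first identity in \eqref{cosine}.

It follows that $\Phi(s)/s$ converges in law to $U+\sqrt{U^2-1}\cos\Theta$ as $s\to\infty$. Since $I_0(w)\sim e^w/\sqrt{2\pi w}$, its density $sQ(s,sy)$ converges to \eqref{Bdensity}. This proves the second identity. By \eqref{product} and \eqref{Laplace}, $\E[P_\alpha(\Phi(s))]=P_\alpha(s)\E[P_\alpha(U)]=P_\alpha(s)\E[B_W^\alpha]$.
\end{proof}

In particular $\Phi(s)$ is finite and tends to infinity with $s$. We set $\Phi(\infty):=\infty$. For fixed $s$ and $z$,
\begin{equation}\label{duality}
\{\Phi(s)<z\}=\{\Psi(z)>s\}\quad\text{a.s.}
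\end{equation}

Let $\sigma(x)$ be the final local time at $x$ of the VRJP on $\T_x$. Let $\tau(x)$ be the final local time at $x_*$ of the VRJP on $\{x_*\}\cup\T_x$. In the first of these walks, an excursion into $\T_{xi}$ fails to return exactly when it starts at $Z_x=\tau(xi)$. The second walk is the first one with visits to $x_*$ inserted. Therefore
\begin{equation}\label{recursion}
\sigma(x)=\min_{i\le\nu(x)}\tau(xi),\qquad\tau(x)=\Phi_x(\sigma(x)),
\end{equation}
and $\Phi_x$ is independent of $\sigma(x)$. By Fact \ref{fact_transient}, these variables are finite if and only if $\T_x$ is infinite. Thus $H(1)=1$, $H(\infty)=q$ and $\P(\sigma>z)=f(H(z))$. We set
\[
V:=f'(H),\qquad u:=1-H,\qquad u_\sigma:=1-f(H).
\]

\begin{lemma}\label{lem_density}
On $[1,\infty)$, the variables $\tau$ and $\sigma$ have densities $h$ and $h_\sigma=Vh$. Both are continuous, positive, bounded and nonincreasing, and
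\begin{equation}\label{eigen}
h(s)=\int_1^\infty Q(s,z)h_\sigma(z)\,\d z=\E[h_\sigma(\Phi(s))].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{recursion}, $\tau$ has the density $h(s)=\E[Q(\sigma,s);\sigma<\infty]$, which is continuous, positive and at most $W$. Differentiating $f(H)$ gives $h_\sigma=Vh$. The symmetry of $Q$ gives \eqref{eigen}.

For the monotonicity, let $\tau_n$ be the local time at $\rho_*$ when generation $n$ is first reached, with $\tau_n=\infty$ if this never happens. Denote its tail by $H_n$ and its density by $h_n$. Then $h_0=Q(1,\cdot)$ is nonincreasing. The argument above gives $h_{n+1}(s)=\E[(f'(H_n)h_n)(\Phi(s))]$. Since $\Phi$ is nondecreasing, every $h_n$ is nonincreasing. As $\tau_n\uparrow\tau$, the function $H$ is a limit of convex functions. So $h$ is nonincreasing, and so is $Vh$.
\end{proof}

\subsection{Local Times Seen from the Ray}

On $\mathcal S$, let $\xi_0:=\rho$ and let $\xi_{n+1}$ be the child of $\xi_n$ which minimises $\tau$. It is a.s.\ unique. The walk escapes along the ray $(\xi_n)_{n\ge0}$, and its final local time at $\xi_n$ is $z_n:=\sigma(\xi_n)$. The \emph{$n$-th bush} is $\T_{\xi_n}\setminus\T_{\xi_{n+1}}$, marked with the final local times. Let $N_n$ be the number of jumps from $\xi_{n+1}$ to $\xi_n$.

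\begin{proposition}\label{prop_ray}
Under $\P(\cdot\,|\,\mathcal S)$, the sequence $(z_n)_{n\ge0}$ is a Markov chain with initial density $h_\sigma/(1-q)$ and kernel
\[
\Pi(z,\d z'):=\frac{Q(z,z')h_\sigma(z')}{h(z)}\,\d z' .
\]
It is reversible for the probability measure $\varpi(\d z):=\mathscr C^{-1}h(z)h_\sigma(z)\,\d z$. Given the chain, the bushes and the $N_n$ are independent, with the following laws.
\begin{itemize}
\item[(1)] The vertex $\xi_n$ has $j$ children off the ray with probability $(j+1)p_{j+1}H(z_n)^j/V(z_n)$. Their subtrees are independent, each conditioned on $\tau>z_n$ and explored until $Z_{\xi_n}=z_n$.
\item[(2)] The probability that $N_n=j$ is proportional to the $j$-th term of $Q(z_n,z_{n+1})$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a line of descent $\rho=x_0,x_1,\dots,x_n$. Put $s_n:=\sigma(x_n)$ and $s_{j-1}:=\Phi_{x_j}(s_j)$. By \eqref{recursion}, the ray passes through $x_n$ if and only if $s_n<\infty$ and, for each $1\le j\le n$, every sibling $y$ of $x_j$ satisfies $\tau(y)>s_{j-1}$. In that case $z_j=s_j$ for all $j\le n$.

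The subtree at $x_n$, the edge processes along the line and the subtrees of the siblings are independent. Summing over the lines of descent, we find that $(z_0,\dots,z_n)$ has on $\mathcal S$ the density
\[
h_\sigma(z_n)\prod_{j=1}^nQ(z_j,z_{j-1})V(z_{j-1})=h_\sigma(z_0)\prod_{j=1}^n\frac{Q(z_{j-1},z_j)h_\sigma(z_j)}{h(z_{j-1})}.
\]
The same factorisation gives the conditional laws (1) and (2). We have $0<\mathscr C=\int hh_\sigma\,\d z\le W$. Finally, $\varpi(\d z^-)\Pi(z^-,\d z^+)$ has the density \eqref{double}, which is symmetric.
\end{proof}

We write $\E_\varpi$ for the expectation when the chain starts from $\varpi$. Let $\mathcal B$ be the $0$-th bush. The function $hf(H)$ is continuous and decreases to $0$, so $-\d(hf(H))$ is a finite positive measure on $(1,\infty)$.

\begin{lemma}\label{lem_bush}
For every measurable $\phi:[1,\infty)\to[0,\infty)$ with $\phi(1)=0$,
\[
\E_\varpi\Big[\sum_{x\in\mathcal B}\phi(Z_x(\infty))\Big]=\frac1{\mathscr C}\int_1^\infty\phi\;\big(-\d(hf(H))\big).
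\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $\phi$ is bounded. Define $Kr(z):=\E[r(\Psi(z))]$. Let $r_n(s)$ be the expectation, on the event $\{\sigma>s\}$, of $\sum_{|x|=n}\phi(Z_x)$ evaluated at the time when $Z_\rho$ reaches $s$. By \eqref{duality} and \eqref{recursion}, we have $\{\tau>z\}=\{\sigma>\Psi(z)\}$ a.s. Hence
\[
u=Ku_\sigma,\qquad r_0=\phi f(H),\qquad r_{n+1}=V\,Kr_n .
\]
Put $R:=\sum_{n\ge0}Kr_n$. It satisfies $R(1)=0$ and $R=K(\phi f(H)+VR)$.

We first show that $R$ is bounded. Let $e(z):=\P(\Psi(z)>1)=1-e^{-W(z-1)}$. Since $u$ is concave, increasing and vanishes at $1$, there is $\delta>0$ with $u\ge\delta e$. The difference $u_\sigma(z)-V(z)u(z)$ is the probability that at least two children of the root have $\tau\le z$. It is therefore at least $\P(\nu\ge2)u(z)^2\ge c\,u_\sigma(z)^2$, where $c:=\P(\nu\ge2)/m^2$. As $u_\sigma(1)=0$, the Cauchy--Schwarz inequality gives $K(u_\sigma^2)\ge u^2/e\ge\delta u$ on $(1,\infty)$. Thus
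\[
K(Vu)\le(1-c\delta)u .
\]
Also $Kr_0\le\|\phi\|_\infty e\le\|\phi\|_\infty u/\delta$. By induction, $Kr_n\le\|\phi\|_\infty\delta^{-1}(1-c\delta)^nu$, so $R$ is bounded.

Given $z_0=z$, the mean number of children of $\rho$ off the ray is $H(z)f''(H(z))/V(z)$. Each of their subtrees contributes $R(z)/H(z)$ on average. Therefore
\begin{equation}\label{bush1}
\mathscr C\,\E_\varpi\Big[\sum_{x\in\mathcal B}\phi(Z_x(\infty))\Big]=\int_1^\infty\phi\,hh_\sigma\,\d z+\int_1^\infty f''(H)h^2R\,\d z .
\end{equation}

The last integral is computed by reversal. Consider the finite measures $\mu:=-\d h$ and $\mu_\sigma:=-\d h_\sigma=V\mu+f''(H)h^2\,\d z$. By \eqref{eigen} and \eqref{duality}, for $s\ge1$,
\[
\mu((s,\infty))=\E[h_\sigma(\Phi(s))]=\int\P(\Psi(z)>s)\,\mu_\sigma(\d z).
\]
Hence $\int r\,\d\mu=\int Kr\,\d\mu_\sigma$ for every bounded $r$ vanishing at $1$. With $r=\phi f(H)+VR$ we obtain
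\[
\int\phi f(H)\,\d\mu+\int VR\,\d\mu=\int R\,\d\mu_\sigma=\int VR\,\d\mu+\int f''(H)h^2R\,\d z .
\]
The term $\int VR\,\d\mu$ is finite and cancels. We insert the result in \eqref{bush1} and use $-\d(hf(H))=hh_\sigma\,\d z+f(H)\,\d\mu$.
\end{proof}

\subsection{Speed Formula}

\begin{proof}[Proof of Theorem \ref{thm_formula}]
Let $D_n$ be the total time spent in the $n$-th bush, and $S_n$ the number of its visited vertices. Lemma \ref{lem_bush}, applied to $\phi(z)=z-1$ and to $\phi=\mathbf 1_{(1,\infty)}$, gives
\[
\E_\varpi[D_0]=\frac1{\mathscr C}\int_1^\infty hf(H)\,\d z=\frac1{\mathscr C}\int_q^1f(y)\,\d y,\qquad\E_\varpi[S_0]=\frac{h(1)}{\mathscr C}<\infty .
\]
The kernel $\Pi$ has a positive density. So under $\P_\varpi$ the chain is stationary and ergodic, and by Proposition \ref{prop_ray} the same holds for $(D_n,S_n,N_n)_{n\ge0}$. The true initial law is absolutely continuous with respect to $\varpi$. Hence a.s.\ on $\mathcal S$,
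\[
\frac1n\sum_{j<n}D_j\to\E_\varpi[D_0],\qquad\max_{j<n}S_j=o(n),
\]
and the indices $n_1<n_2<\cdots$ with $N_{n_i-1}=0$ have positive density. In particular $n_{i+1}/n_i\to1$.

The edge $(\xi_{n_i-1},\xi_{n_i})$ is crossed exactly once, at the time $t_i=\sum_{j<n_i}D_j$. For $t_i\le t<t_{i+1}$ we have
\[
n_i\le|X_t|\le n_{i+1}+\max_{j<n_{i+1}}S_j .
\]
Thus $t_i\to\infty$ and $|X_t|/t\to1/\E_\varpi[D_0]$.
\end{proof}

\section{VRJP near the critical point}\label{sec_critical}

We now assume $f''(1)<\infty$ and $W\in(W_c,W_c+1]$. The constants $c,C$, and those implicit in $O(\cdot)$, depend only on the offspring law. All limits are taken as $W\downarrow W_c$.

The defect of linearity in \eqref{recursion} is measured by
\[
G:=mu-u_\sigma,\qquad\d G=(m-f'(H))\,h\,\d z .
\]
This is a positive measure of mass $(m-1)(1-q)$, and $\d G\le f''(1)\,uh\,\d z$. By \eqref{recursion} and Lemma \ref{lem_reversal},
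\begin{equation}\label{identity}
\int P_\alpha h\,\d z=\lambda_W(\alpha)\int P_\alpha h_\sigma\,\d z,\qquad\int P_\alpha\,\d G=(m\lambda_W(\alpha)-1)\int P_\alpha h_\sigma\,\d z .
\end{equation}
In particular, with $\widehat G(k):=\int\varphi_k\,\d G$,
\begin{equation}\label{transform}
\widehat h(k)=\Lambda(W,k)\,\widehat h_\sigma(k),\qquad\widehat G(k)=(m\Lambda(W,k)-1)\,\widehat h_\sigma(k).
\end{equation}

\subsection{Scaling Limit of the Local Time}

Define the scale $\kappa=\kappa(W)$ by $H(\kappa)=(1+q)/2$. Note that $G(\kappa)$ is a positive constant which does not depend on $W$.

\begin{lemma}\label{lem_apriori}
\begin{itemize}
\item[(1)] For $q<y_1<y_2<1$ there is $K_0$, independent of $W$, such that $H(z)\le y_2$ implies $H(K_0z)\le y_1$.
\item[(2)] For $y\ge1/\kappa$, we have $u(\kappa y)\le Cy^{1/3}$ and $G(\kappa y)\le Cy^{2/3}$.
\item[(3)] If $p_0=p_1=0$, then for each $p>0$ there is $C_p$ with $\E[\sigma^p]\le\E[\tau^p]\le C_p\kappa^p$.
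\item[(4)] $\kappa\to\infty$.
\end{itemize}
Statements (1) and (3) hold for all $W>W_c$.
\end{lemma}

\begin{proof}
(1) By \eqref{cosine}, $\tau$ is stochastically smaller than $2U\sigma$, with $U$ independent of $\sigma$. So $H(K_1z)\le\P(2U>K_1)+f(H(z))$ for all $K_1\ge1$. Let $2\eta$ be the minimum of $y-f(y)$ on $[y_1,y_2]$, which is positive. Choose $K_1$ such that $\P(2U>K_1)\le\eta$ for all $W\ge W_c$. Whenever $H(z)\in[y_1,y_2]$, we get $H(K_1z)\le H(z)-\eta$. Hence $K_0=K_1^{\lceil1/\eta\rceil}$ works.

(2) Let $\psi:=P_{-1/3}$. By \eqref{lambda} and compactness, $m\lambda_W(-\frac13)-1\ge c$. So \eqref{identity} gives
\[
\int\psi h\,\d z\le C\int\psi\,\d G\le C_1\int\psi\,uh\,\d z .
\]
Fix $\delta<(1-q)/2$ with $0<C_1\delta\le\frac12$, and define $z_\delta$ by $u(z_\delta)=\delta$. We split the last integral at $z_\delta$ and use \eqref{Pbounds}:
\[
\int\psi h\,\d z\le\frac12\int\psi h\,\d z+Cz_\delta^{-1/3}.
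\]
The left-hand side is finite, and $z_\delta\ge c\kappa$ by (1). Using \eqref{Pbounds} again, $\E[\tau^{-1/3}]\le C\kappa^{-1/3}$. Markov's inequality bounds $u$, and $G\le f''(1)u^2/2$.

(3) Now $q=0$ and $f(H)\le H^2$, so $\sigma$ is stochastically smaller than $\tau$. Let $A_p$ be the value of $\E[(2U)^p]$ at $W_c$. Put $\delta:=1/(4A_p)$ and define $z'$ by $H(z')=\delta$. For every $n$,
\[
\E[(\tau\wedge n)^p]\le A_p\,\E[(\sigma\wedge n)^p]\le A_p\big(z'^p+\delta\,\E[(\tau\wedge n)^p]\big).
\]
Hence $\E[\tau^p]\le2A_pz'^p$. By (1), $z'/\kappa$ is bounded.

(4) By \eqref{Pbounds} and \eqref{transform}, $(2\kappa)^{-1/2}G(\kappa)\le\widehat G(0)\le m\Lambda(W,0)-1\to0$.
\end{proof}

Let $G_\kappa(\d y)$ be the image of $\d G$ under $z\mapsto y=z/\kappa$. By Lemma \ref{lem_apriori}(2),
\begin{equation}\label{UI}
\int\big(y^{-7/12}+y^{-1/2}\log^2y\big)\,G_\kappa(\d y)\le C .
\end{equation}
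We define
\[
g:=\int y^{-1/2}G_\kappa(\d y),\qquad\zeta:=\frac1g\int y^{-1/2}\log y\;G_\kappa(\d y),\qquad l:=\log(8\kappa)+\zeta .
\]
Then $G(\kappa)\le g\le C$ and $|\zeta|\le C$.

\begin{proposition}\label{prop_limit}
The variables $\tau/\kappa$ and $\sigma/\kappa$ converge in distribution to $\tau_\circ$ and $\sigma_\circ$, which solve \eqref{wave} and are infinite with probability $q$. The numbers $g$ and $\zeta$ converge to the corresponding quantities $g_\circ>0$ and $\zeta_\circ$ of the measure $G_\circ$ with distribution function $m\P(\tau_\circ\le y)-\P(\sigma_\circ\le y)$. Moreover, $\E[\tau_\circ^{-1/2}]=\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_apriori}(1) and (2), the laws of $\tau/\kappa$ conditioned on $\tau<\infty$ are tight in $(0,\infty)$. Take a subsequential limit $\tau_\circ$ of $\tau/\kappa$. Along this subsequence, $\sigma/\kappa$ converges to the minimum $\sigma_\circ$ of $\nu$ copies of $\tau_\circ$. On $\mathcal S$, by \eqref{cosine}, $\tau/\kappa$ has the law of
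\[
\frac\sigma\kappa\Big(U+\sqrt{1-\sigma^{-2}}\sqrt{U^2-1}\cos\Theta\Big).
\]
Since $\kappa\to\infty$, we have $\sigma\to\infty$ in probability. Hence $\tau_\circ\overset{(d)}=B_{W_c}\sigma_\circ$.

It follows that $\tau_\circ$ has a positive density on $(0,\infty)$, and that $\P(\tau_\circ>1)=(1+q)/2$. By Fact \ref{fact_unique}, this determines its law, so the whole family converges. The measures $G_\kappa$ converge weakly to $G_\circ$, and \eqref{UI} gives the convergence of $g$ and $\zeta$.

Suppose that $\E[\tau_\circ^{-1/2}]<\infty$. The definition of $G_\circ$ gives $\E[\sigma_\circ^{-1/2}]=m\E[\tau_\circ^{-1/2}]-g_\circ$. On the other hand, \eqref{wave} and $\E[B_{W_c}^{-1/2}]=1/m$ give $\E[\sigma_\circ^{-1/2}]=m\E[\tau_\circ^{-1/2}]$. This contradicts $g_\circ>0$.
\end{proof}

\subsection{Size of the Scale}

\begin{lemma}\label{lem_Ghat}
Uniformly in $k\ge0$,
\[
\widehat G(k)=\frac{\sqrt2\,g}{\pi\sqrt\kappa}\Big[\frac{\sin(kl)}k+O\big(k\wedge1+\kappa^{-1/12}\big)\Big].
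\]
\end{lemma}

\begin{proof}
We integrate the expansion of Lemma \ref{lem_phi} at $z=\kappa y$ against $G_\kappa$. Since $z\ge1$, we have $z^{-1/2}\le\kappa^{-1/12}y^{-1/12}$. So \eqref{UI} controls the error term.

For the main term, write $\log8z=l+w$ with $w:=\log y-\zeta$. If $k\ge1$, both $\sin(k(l+w))/k$ and $\sin(kl)/k$ are $O(1)$ and we are done. If $k\le1$, we use
\[
\Big|\frac{\sin(k(l+w))}k-\frac{\sin(kl)}k-w\cos(kl)\Big|\le\frac{kw^2}2 .
\]
The integral of $w$ against $y^{-1/2}G_\kappa(\d y)$ vanishes by the choice of $\zeta$. That of $w^2$ is bounded by \eqref{UI}.
\end{proof}

So $\widehat G$ has a zero near $\pi/l$. By \eqref{transform}, this zero belongs either to $\widehat h_\sigma$ or to $m\Lambda-1$. The next proposition excludes the first possibility.

\begin{proposition}\label{prop_omega}
For $W$ close to $W_c$, there is $\omega=\omega(W)>0$ such that
\[
\frac\pi\omega=l+O(1/l)\qquad\text{and}\qquad m\Lambda(W,\omega)=1 .
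\]
\end{proposition}

\begin{proof}
We have $l\to\infty$ and $\kappa^{-1/12}=O(1/l)$. At $k_\pm:=\pi/(l\pm C_1/l)$,
\[
\frac{\sin(k_\pm l)}{k_\pm}=\pm\frac{C_1}l(1+o(1)).
\]
The error in Lemma \ref{lem_Ghat} is at most $C/l$ there, with $C$ independent of $C_1$. For a large fixed $C_1$, the continuous function $\widehat G$ therefore has a zero $\omega$ between $k_+$ and $k_-$. By \eqref{transform}, it remains to show that $\widehat h(\omega)=\E[\varphi_\omega(\tau);\tau<\infty]$ is positive.

For $z=\kappa y$ we have $\pi/\omega-\log8z=\zeta_\circ-\log y+o(1)$, uniformly in $y$. Since $\sin(\omega\log8z)=\sin(\omega(\pi/\omega-\log8z))$, Lemma \ref{lem_phi} gives
\begin{equation}\label{philimit}
\sqrt\kappa\,\varphi_\omega(\kappa y)\to\frac{\sqrt2}\pi\,y^{-1/2}(\zeta_\circ-\log y)
\end{equation}
uniformly on compact subsets of $(0,\infty)$. Let $y_0:=e^{\zeta_\circ-2}$. The same lemma gives, for $y\ge y_0$,
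\[
|\sqrt\kappa\,\varphi_\omega(\kappa y)|\le Cy^{-1/2}(1+|\log y|)\le C_2 .
\]

Next, $\varphi_\omega\ge0$ on $[1,\kappa y_0]$ when $W$ is close to $W_c$. Indeed, write $z=\cosh r$. If $\omega r\le\pi/2$, this follows from \eqref{Mehler}. Otherwise $\omega\log8z\in[\pi/2,\pi-\omega]$. Then the main term in the bracket of Lemma \ref{lem_phi} is at least $\sin(\omega)/\omega$, while the error tends to $0$.

With \eqref{philimit} and Proposition \ref{prop_limit}, we obtain for every $y_1\in(0,y_0)$
\[
\liminf\sqrt\kappa\,\widehat h(\omega)\ge\frac{\sqrt2}\pi\,\E\big[\tau_\circ^{-1/2};\,y_1<\tau_\circ<y_0\big]-C_2 .
\]
The right-hand side tends to infinity as $y_1\downarrow0$, because $\E[\tau_\circ^{-1/2}]=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_time}]
The function $\Lambda$ is smooth in $(W,k^2)$, and by \eqref{constants},
\[
m\Lambda(W_c+\eps,k)-1=a\eps-bk^2+O(\eps^2+k^4).
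\]
Since $\omega\to0$, Proposition \ref{prop_omega} yields
\begin{equation}\label{omega}
\omega=\sqrt{a\eps/b}\,(1+O(\eps)),\qquad l=\frac\pi\omega+o(1)=\frac{c_*}{\sqrt\eps}+o(1).
\end{equation}
Put $\gamma:=e^{-\zeta_\circ}/8$. By the definition of $l$,
\begin{equation}\label{kappa}
\kappa\sim\gamma\,e^{c_*/\sqrt\eps}.
\end{equation}
So $e^{-c_*/\sqrt\eps}\sigma$ converges in distribution to $\gamma\sigma_\circ$.

The pair $(\gamma\tau_\circ,\gamma\sigma_\circ)$ solves \eqref{wave}. It satisfies the first condition in \eqref{normalisation}, because $\log(8\gamma y)=\log y-\zeta_\circ$, and no other multiple does. It is thus the normalised solution $(\tau_*,\sigma_*)$, and
\begin{equation}\label{gstar}
g_*=\gamma^{-1/2}g_\circ .
\end{equation}
When $p_0=p_1=0$, Lemma \ref{lem_apriori}(3) shows that all positive powers of $\sigma/\kappa$ are uniformly integrable. This gives the convergence of the moments.
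\end{proof}

The same proof covers a root with any fixed number $j\ge1$ of children, such as the root of the full $(d+1)$-regular tree. One replaces $\sigma_*$ by the minimum of $j$ copies of $\tau_*$.

\subsection{Speed near the Critical Point}

\begin{proof}[Proof of Theorem \ref{thm_speed}]
The densities $h$ and $h_\sigma$ are bounded and integrable. By \eqref{Plancherel} and \eqref{transform},
\begin{equation}\label{Cplancherel}
\mathscr C=\int_0^\infty\Lambda(W,k)\,\widehat h_\sigma(k)^2\,k\tanh(\pi k)\,\d k .
\end{equation}
Choose $k_0\in(0,1]$ such that the derivative of $m\Lambda$ with respect to $k^2$ is at most $-b/2$ for $k\le k_0$ and $W$ close to $W_c$.

We start with $k\ge k_0$. Three integrations by parts in \eqref{Lambda} give $|\Lambda(W,k)|\le Ck^{-3}$. We have $m\Lambda(W_c,k)<1$ for $k\ne0$, and $\Lambda(W,\cdot)\to\Lambda(W_c,\cdot)$ uniformly. Hence $1-m\Lambda(W,k)\ge c$ for $k\ge k_0$ and $W$ close to $W_c$. By Lemma \ref{lem_Ghat} and \eqref{transform}, $|\widehat h_\sigma(k)|\le C\kappa^{-1/2}$ in this range. So it contributes $O(1/\kappa)$ to \eqref{Cplancherel}.

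For $k\le k_0$ we put $k=\omega y$ and
\[
J(y):=\frac{\pi b\sqrt\kappa\,\omega^3}{\sqrt2\,g}\,\widehat h_\sigma(\omega y).
\]
Fix $y\ge0$ with $y\ne1$. Since $m\Lambda(W,\omega)=1$, we have $m\Lambda(W,\omega y)-1\sim b\omega^2(1-y^2)$. As $\omega l\to\pi$, Lemma \ref{lem_Ghat} and \eqref{transform} give
\[
J(y)\to\frac{\sin(\pi y)}{y(1-y^2)} .
\]
The inequality $|\varphi_k|\le\varphi_0$ implies $|J(y)|\le J(0)\le C$ for all $y$. For $2\le y\le k_0/\omega$, we have
\[
1-m\Lambda(W,\omega y)\ge\frac b2\,\omega^2(y^2-1),\qquad|\widehat G(\omega y)|\le\frac C{\sqrt\kappa\,\omega y},
\]
and hence $|J(y)|\le Cy^{-3}$. By dominated convergence, the contribution of $[0,k_0]$ to \eqref{Cplancherel} is
\[
\frac{2g^2}{\pi^2b^2\kappa\,\omega^3}\int_0^{k_0/\omega}\Lambda(W,\omega y)\,J(y)^2\,y\,\frac{\tanh(\pi\omega y)}\omega\,\d y\sim\frac{2g^2}{\pi mb^2\kappa\,\omega^3}\int_0^\infty\frac{\sin^2(\pi y)}{(1-y^2)^2}\,\d y .
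\]
We have $\sin(\pi y)/(1-y^2)=\int_0^\pi\sin t\,\sin(yt)\,\d t$. By Plancherel's formula for the sine transform, the last integral equals $\pi^2/4$. Altogether,
\[
\mathscr C\sim\frac{\pi g^2}{2mb^2\kappa\,\omega^3}.
\]
By \eqref{kappa} and \eqref{gstar}, $g^2/\kappa\sim g_*^2e^{-c_*/\sqrt\eps}$. By \eqref{omega}, $b^2\omega^3\sim a^{3/2}b^{1/2}\eps^{3/2}$. Theorem \ref{thm_formula} completes the proof.
\end{proof}

\subsection{The Hyperbolic Sigma Model}

\begin{proof}[Proof of Corollary \ref{cor}]
On a finite graph, the isomorphism theorem of Bauerschmidt, Helmuth and Swan \cite{BHS} states that
\[
\langle\mathsf x_\rho\mathsf x_j\rangle=\int_0^\infty e^{-\mathsf ht}\,\P(X_t=j)\,\d t,
\]
where $X$ is the VRJP on that graph started at $\rho$. The VRJP on the first $n$ generations agrees with the VRJP on $\T$ until generation $n$ is reached, and this time tends to infinity with $n$. Letting $n\to\infty$ and then $\mathsf h\downarrow0$, we get
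\[
\langle\mathsf x_\rho\mathsf x_j\rangle_W^+=\E[Z_j(\infty)-1].
\]
The first claim now follows from Theorem \ref{thm_time}. For the second, we must show that $E_n:=\E[\sum_{|x|=n}(Z_x(\infty)-1)]$ tends to $1/v$.

Take a line of descent $\rho=x_0,\dots,x_n=x$ and a number $s>1$. Put $s_n:=s$ and $s_{j-1}:=\Phi_{x_j}(s_j)$. Up to a null event, $Z_x(\infty)>s$ if and only if $\sigma(x)>s$ and, for each $1\le j\le n$, every sibling $y$ of $x_j$ has $\tau(y)>s_{j-1}$. We sum over $x$ and integrate over $s$. Since $\int Q(s,z)V(z)\phi(z)\,\d z=h(s)\,\Pi(\phi/h)(s)$, this gives
\[
E_n=\int_1^\infty f(H)\,h\;\Pi^n(1/h)\,\d s=\mathscr C\int\frac{f(H)}{h_\sigma}\;\Pi^n(1/h)\,\d\varpi .
\]
Both $1/h$ and $f(H)/h_\sigma$ belong to $L^2(\varpi)$. Indeed, their squared norms are $\mathscr C^{-1}\int V\,\d z$ and $\mathscr C^{-1}\int f(H)^2/V\,\d z$. These are finite because $f(y)=y^d$ with $d\ge2$, and $\E[\tau]<\infty$ by Lemma \ref{lem_apriori}(3).

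The operator $\Pi$ is a self-adjoint contraction of $L^2(\varpi)$. Since $\Pi^2$ has a positive density, it fixes only the constants. By the spectral theorem, $\Pi^n(1/h)$ converges in $L^2(\varpi)$ to $\int h^{-1}\,\d\varpi=1/\mathscr C$. Hence
\[
E_n\to\frac1{\mathscr C}\int_1^\infty hf(H)\,\d z=\frac1v . \qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} E. A\"id\'ekon. Speed of the biased random walk on a Galton--Watson tree. \emph{Probab. Theory Related Fields} 159 (2014), 597--617.
\bibitem{ABM} G. Alsmeyer, J. D. Biggins and M. Meiners. The functional equation of the smoothing transform. \emph{Ann. Probab.} 40 (2012), 2069--2105.
\bibitem{BS} A.-L. Basdevant and A. Singh. Continuous-time vertex reinforced jump processes on Galton--Watson trees. \emph{Ann. Appl. Probab.} 22 (2012), 1728--1743.
\bibitem{BHS} R. Bauerschmidt, T. Helmuth and A. Swan. Dynkin isomorphism and Mermin--Wagner theorems for hyperbolic sigma models and recurrence of the two-dimensional vertex-reinforced jump process. \emph{Ann. Probab.} 47 (2019), 3375--3396.
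\bibitem{BBS} J. Berestycki, N. Berestycki and J. Schweinsberg. Survival of near-critical branching Brownian motion. \emph{J. Stat. Phys.} 143 (2011), 833--854.
\bibitem{BD} \'E. Brunet and B. Derrida. Shift in the velocity of a front due to a cutoff. \emph{Phys. Rev. E} 56 (1997), 2597--2604.
\bibitem{CZ} X. Chen and X. Zeng. Speed of vertex-reinforced jump process on Galton--Watson trees. \emph{J. Theoret. Probab.} 31 (2018), 1166--1211.
\bibitem{C} A. Collevecchio. Limit theorems for vertex-reinforced jump processes on regular trees. \emph{Electron. J. Probab.} 14 (2009), 1936--1962.
\bibitem{DV02} B. Davis and S. Volkov. Continuous time vertex-reinforced jump processes. \emph{Probab. Theory Related Fields} 123 (2002), 281--300.
\bibitem{DV04} B. Davis and S. Volkov. Vertex-reinforced jump processes on trees and finite graphs. \emph{Probab. Theory Related Fields} 128 (2004), 42--62.
\bibitem{Ef} K. Efetov. \emph{Supersymmetry in Disorder and Chaos}. Cambridge University Press, 1997.
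\bibitem{Er} A. Erd\'elyi, W. Magnus, F. Oberhettinger and F. G. Tricomi. \emph{Higher Transcendental Functions}, Vol. I. McGraw-Hill, 1953.
\bibitem{GHS} N. Gantert, Y. Hu and Z. Shi. Asymptotics for the survival probability in a killed branching random walk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 47 (2011), 111--129.
\bibitem{GM} I. A. Gruzberg and A. D. Mirlin. Phase transition in a model with non-compact symmetry on Bethe lattice and the replica limit. \emph{J. Phys. A} 29 (1996), 5333--5345.
\bibitem{He} S. Helgason. \emph{Groups and Geometric Analysis}. Academic Press, 1984.
\bibitem{KKS} H. Kesten, M. V. Kozlov and F. Spitzer. A limit law for random walk in a random environment. \emph{Compositio Math.} 30 (1975), 145--168.
\bibitem{Lin} S. Lin. Harmonic measure for biased random walk in a supercritical Galton--Watson tree. \emph{Bernoulli} 25 (2019), 3652--3672.
\bibitem{PW} R. Poudevigne-Auboiron and P. Wildemann. $\mathbb H^{2|2}$-model and vertex-reinforced jump process on regular trees: infinite-order transition and an intermediate phase. arXiv:2309.01221.
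\bibitem{QX} D. Qian and Y. Xiao. Speed of random walks in Dirichlet environment on a Galton--Watson tree. arXiv:2405.11845.
\bibitem{R} P. Rousselin. Invariant measures, Hausdorff dimension and dimension drop of some harmonic measures on Galton--Watson trees. arXiv:1708.06965.
\bibitem{ST} C. Sabot and P. Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17 (2015), 2353--2378.
\bibitem{S} F. Schwarzfischer. A proof of the Lyons--Pemantle--Peres monotonicity conjecture for high offspring laws. arXiv:2611.25882.
\bibitem{Z} M. R. Zirnbauer. Localization transition on the Bethe lattice. \emph{Phys. Rev. B} 34 (1986), 6394--6408.
\end{thebibliography}

\end{document}
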